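\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}

\begin{document}

\title{Game Tree Evaluation with and without Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Boolean game tree, or read-once formula, is a tree of AND and OR gates whose leaves are distinct variables. Saks and Wigderson showed in 1986 that such trees can be evaluated, without error, by randomized algorithms that read few leaves. Santha then proved that for well-balanced trees, allowing a constant probability of error saves only a constant factor. For trees of arbitrary shape the question has remained open.

We prove that the zero-error and the bounded-error randomized query complexities of every read-once formula are within an absolute constant factor of each other, for any shape, depth and query costs.

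The proof shares one feature with the approach taken by Boodaghians, Fusco, Lazos and Leonardi for Pandora's Box Problem on trees: a whole subtree is treated as one box and summarized by a reservation value. The main new fact is that if an OR gate barely raises the reservation value of one input, then its other input has a cheap test with very few false positives.
\end{abstract}

\section{Introduction}

Game tree evaluation is one of the first problems for which randomization was shown to help. We are given a read-once formula $f$ over AND, OR and NOT. The input $x$ is hidden, and reading $x_i$ costs $c_i>0$. The goal is to determine $f(x)$ as cheaply as possible. A deterministic algorithm must read every variable in the worst case. For the complete binary tree with $n$ leaves, alternating gates and unit costs, Saks and Wigderson~\cite{SW} showed that the randomized complexity is $\Theta(n^{0.753\ldots})$.

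There are two natural ways to measure this complexity. A \emph{Las Vegas} algorithm never errs, so it must continue until the values it has read prove the answer. We write $R_0(f)$ for the best worst-case expected cost of such an algorithm. A \emph{Monte Carlo} algorithm may err with probability $1/3$, so it can stop on statistical evidence alone. We write $R(f)$ for its best worst-case cost. Clearly $R(f)=O(R_0(f))$. For general Boolean functions, $R_0$ can be almost as large as $R^2$~\cite{ABB}.

Santha~\cite{Santha} showed that no such gap occurs for a class of well-balanced read-once formulas. His proof extends the lower bound of~\cite{SW} to algorithms with error, and matches it with a \emph{directional} algorithm, one that finishes each subformula before starting another. This route is closed for general formulas, where directional algorithms can lose a polynomial factor~\cite{Ver,AmanoDir} and no formula for either complexity is known.

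In this paper we answer the question for all read-once formulas. We do not identify an optimal algorithm. We show instead how to turn statistical evidence about the subformulas into a proof, with constant overhead in total.

\subsection{Overview of Results and Methods}

\subsubsection{Errors Save Only a Constant Factor.}

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every read-once formula $f$ and all positive query costs,
\[
R_0(f)\le C\cdot R(f).
\]
More generally, if an algorithm errs with probability at most $\varepsilon<1/2$ on every input, then on some input its expected cost is at least $(1-2\varepsilon)^2R_0(f)/C$.
\end{thm}

Thus every zero-error lower bound for a read-once formula also holds with bounded error. The constant we obtain is large, and we have not tried to optimize it. As usual in query complexity, only queries are charged.

\subsubsection{Reservation Values.}
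In Pandora's Box Problem, Weitzman~\cite{Weitzman} gives each box a \emph{reservation value}, at which the searcher is indifferent between opening it and stopping. Boodaghians, Fusco, Lazos and Leonardi~\cite{BFLL} handle boxes arranged in a tree by defining this value against the best \emph{partial} exploration of what lies ahead. This lets them treat a group of boxes as a single \emph{macro-box}, and reason about a tree one line at a time.

We borrow these terms and define an analogous value for formulas. A searcher is paid for the evidence it collects about the value of $f$, measured in squared Hellinger distance, and may stop whenever it likes. The reservation value $z(f)$ is the rate of pay at which exploring starts to be profitable, under the least favorable prior. It is within a constant factor of $R(f)$. Its advantage over $R(f)$ is that it satisfies inequalities with no constant lost at a gate:
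\[
z(g\wedge s)\ge z(g)+z(s),\qquad z(g\vee s)\ge \tfrac{141}{140}\min\{z(g),z(s)\}.
\]
The second inequality does not say that $z(g\vee s)$ exceeds the \emph{larger} of the two values. Our main technical result says what happens when it barely does.

\begin{thm}\label{thm:flat}
There is an absolute constant $K\ge1$ with the following property. Let $g,s$ be formulas on disjoint variables, and suppose that $z(g\vee s)\le(1+\gamma)z(g)$ for some $\gamma\ge0$. Then there is a randomized test of cost at most $Kz(g)$ that accepts each $1$-input of $s$ with probability at least $9/10$, and each $0$-input of $s$ with probability at most $K\gamma$.
\end{thm}

The cost of this test does not depend on $\gamma$. Ordinary amplification would pay a factor $\log(1/\gamma)$.

\subsubsection{From Evidence to Proof.}
To prove that $f(x)=1$, one must pick a true child at each relevant OR gate. Running a Monte Carlo algorithm at each gate loses a factor that grows with the depth. We instead treat the lighter child of each OR gate as a macro-box, and search the remaining tree from its leaves. Macro-boxes are at first only tested. The few that the search finally relies on are then verified recursively. There are two difficulties.
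\begin{itemize}
\item[(i)] \textbf{Waste.} Success at a gate makes all earlier work below it useless. A random search order keeps the total waste within a constant factor.
\item[(ii)] \textbf{False positives.} A single wrong test on a long path can invalidate everything that is verified beneath it. By Theorem~\ref{thm:flat}, each error probability can be charged to the growth of $z$ at its gate, and these charges telescope.
\end{itemize}
The verified macro-boxes have total reservation value at most $\frac{140}{141}z(f)$, so the cost of the recursion is a convergent geometric series.

\subsection{Related Work}

Most work on formulas of arbitrary shape bounds their complexity in terms of their size. Heiman and Wigderson~\cite{HW} proved the lower bound $\Omega(n^{0.51})$, and Amano~\cite{AmanoLB} raised the exponent to $0.746$ with computer assistance. The Saks--Wigderson exponent for read-once threshold formulas is the subject of recent work of Ben Daniel~\cite{BenDaniel}. Bounds of this kind relate $R_0(f)$ to $R(f)$ only polynomially, since $R(f)$ can be polynomially smaller than $n$. See Reichardt~\cite{Reichardt} for an overview of classical and quantum formula evaluation.

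Besides~\cite{Santha}, the closest earlier result is due to Al-Dhalaan and Ben-David~\cite{AB}. For the $k$-fold composition of a fixed function with itself, they show that the zero-error complexity equals the maximum of the bounded-error and certificate complexities, up to a factor $2^{o(k)}$. The plan of locating a certificate with error and then verifying it recursively is close to theirs. Their result allows any gate, whereas ours allows any shape and loses only a constant.

Several of our tools are known. Ben-David and Blais~\cite{BB} characterized bounded-error complexity by a ratio of cost to squared Hellinger distance, and Claim~\ref{cl:test} is a one-sided variant of that characterization. Direct-sum bounds for AND appear in~\cite{SW,GJPW}. The proof of Claim~\ref{cl:or} uses the cut-and-paste argument of Bar-Yossef, Jayram, Kumar and Sivakumar~\cite{BJKS}. Random depth-first order is the classical device for game trees~\cite{SW}, and amplification by a random walk is standard in noisy search~\cite{FRPU}. Apart from the minimax theorem and elementary probability, we prove everything that we use.

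\section{Model and Preliminaries}

\paragraph{Formulas.}
Without loss of generality, gates have two inputs and negations occur only at the leaves. We identify a node with the subformula rooted at it. By De Morgan's laws, $\neg f$ is a read-once formula with the same number of leaves as $f$. A \emph{restriction} of $f$ is obtained by fixing some variables.

\paragraph{Strategies.}
A \emph{strategy} $\pi$ is a deterministic decision tree that may stop at any time, whether or not $f$ is determined. Each node $\sigma$ of $\pi$ is a partial assignment, and the leaves are called \emph{transcripts}. For a distribution $\nu$ on some of the variables, $\nu(\sigma)$ is the probability that these variables agree with $\sigma$. A \emph{test} is a distribution over strategies whose transcripts are labelled ``accept'' or ``reject''. Its cost is the largest amount that it ever pays.

\paragraph{Priors.}
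A \emph{prior} for $f$ is a pair $\mu=(\mu_0,\mu_1)$, where $\mu_i$ is a distribution on $f^{-1}(i)$. Let $C_i(\pi)$ be the expected cost of $\pi$ under $\mu_i$. With sums taken over transcripts, define
\[
D(\pi)=\tfrac12\sum_\sigma\Big(\sqrt{\mu_1(\sigma)}-\sqrt{\mu_0(\sigma)}\Big)^2=1-\sum_\sigma\sqrt{\mu_0(\sigma)\mu_1(\sigma)},
\qquad
H_T(\pi)=\sum_\sigma\big(\mu_1(\sigma)-T\mu_0(\sigma)\big)_+ ,
\]
where $(t)_+=\max\{t,0\}$. The quantity $D$ is the squared Hellinger distance between the two distributions of the transcript. Its square root is a metric, it is convex in each distribution, and the total variation distance is at most $\sqrt{2D}$. The quantity $H_T$ counts only evidence for $f=1$ at odds greater than $T$.

Lower bounds for a subformula survive when its exploration is interleaved with other queries.

\begin{claim}\label{cl:side}
Let $\mu$ be a prior for $g$, and suppose that every strategy on the variables of $g$ satisfies $C_i\ge\sum_\sigma F(\mu_0(\sigma),\mu_1(\sigma))$ for some function $F$. Let $\nu$ be a distribution on other variables. Then, under $\mu_i\times\nu$, any strategy on all the variables spends at least $\sum_\sigma\nu(\sigma)F(\mu_0(\sigma),\mu_1(\sigma))$ in expectation on the variables of $g$.
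\end{claim}
\begin{proof}
Fix the other variables to $y$. What remains is a strategy for $g$, whose transcripts correspond to the original transcripts consistent with $y$. Apply the hypothesis and average over $y\sim\nu$.
\end{proof}

\section{Reservation Values of Formulas}

We first study a single formula, and then two formulas joined by a gate.

\subsection{A Single Formula}

\begin{definition}[Reservation Value]
The reservation value of a prior $\mu$ is the largest $z$ such that
\[
\max_\pi\big\{zD(\pi)-C_1(\pi)\big\}=0 .
\]
Equivalently, $z(\mu)=\min\{C_1(\pi)/D(\pi):D(\pi)>0\}$. The reservation value of a formula is $z(f)=\max_\mu z(\mu)$. A prior attaining this maximum is called \emph{optimal}.
\end{definition}

The maximum exists: the pairs $(\mu,z)$ with $z\geq 0$ and $C_1(\pi)\ge zD(\pi)$ for all $\pi$ form a nonempty compact set. A literal of $x_i$ has value $c_i$. Restricting a formula to a nonconstant function cannot increase its value, since a prior for the restriction is a prior for the formula.

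The definition charges only for queries made when $f=1$. The other case is not much cheaper.

\begin{claim}\label{cl:zero}
For every prior $\mu$ and strategy $\pi$, we have $C_0(\pi)\ge z(\mu)D(\pi)/20$. Hence $z(f)/20\le z(\neg f)\le20z(f)$.
\end{claim}
\begin{proof}
Let $\pi'$ follow $\pi$, but stop at the first node with $\mu_1(\sigma)>4\mu_0(\sigma)$. Every node at which $\pi'$ queries has $\mu_1(\sigma)\le4\mu_0(\sigma)$, so $C_1(\pi')\le4C_0(\pi)$. If $\pi'$ stops early at $\sigma$, then the transcripts below $\sigma$ contribute to $2D(\pi)$ at most
\[
\mu_0(\sigma)+\mu_1(\sigma)\le5\Big(\sqrt{\mu_1(\sigma)}-\sqrt{\mu_0(\sigma)}\Big)^2 .
\]
So $z(\mu)D(\pi)\le5z(\mu)D(\pi')\le5C_1(\pi')\le20C_0(\pi)$. For the last statement, exchange $\mu_0$ and $\mu_1$.
\end{proof}

\begin{claim}\label{cl:lower}
If an algorithm for $f$ has error at most $\varepsilon<1/2$ and expected cost at most $Q$ on every input, then $z(f)\le2Q/(1-2\varepsilon)^2$.
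\end{claim}
\begin{proof}
Fix an optimal prior. Averaged over the algorithm's coins, the total variation distance between the two transcript distributions is at least $1-2\varepsilon$. By Jensen's inequality, $\E[D]\ge(1-2\varepsilon)^2/2$. Finally, $z(f)\,\E[D]\le\E[C_1]\le Q$.
\end{proof}

Conversely, if exploring is profitable under every prior, then there is a good test.

\begin{claim}\label{cl:test}
Let $T>90$ and $\lambda>0$. Suppose that every prior for $f$ admits a strategy with
\begin{equation}\label{eq:profit}
C_1(\pi)<\lambda\big(D(\pi)/T+H_T(\pi)\big).
\end{equation}
Then there is a test of cost at most $60\lambda$ that accepts each $1$-input with probability at least $9/10$, and each $0$-input with probability at most $90/T$.
\end{claim}
\begin{proof}
Fix a prior $\mu$, and explore in rounds. Let $\sigma$ be what has been read so far, and let $\Lambda=\mu_1(\sigma)/\mu_0(\sigma)$. Accept if $\Lambda\ge T/30$, and reject if $\Lambda\le1/30$. Otherwise, run a strategy satisfying~\eqref{eq:profit} for the prior conditioned on $\sigma$, skipping the variables already known. Write $D_\sigma$ and $H_\sigma$ for its values of $D$ and $H_T$. Each round reads a new variable, since the right side of~\eqref{eq:profit} is positive. So the process ends.

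Summing over the nodes $\sigma$ at which a round starts, the expected cost under $\mu_1$ is at most
\[
\lambda\sum_\sigma\mu_1(\sigma)\big(D_\sigma/T+H_\sigma\big).
\]
An outcome that contributes to $H_\sigma$ multiplies $\Lambda$ by more than $T$, and so leads to acceptance. Hence $\sum_\sigma\mu_1(\sigma)H_\sigma\le1$. Next,
\[
\sqrt{\mu_0(\sigma)\mu_1(\sigma)}\,D_\sigma=\sqrt{\mu_0(\sigma)\mu_1(\sigma)}-\sum_{\sigma'}\sqrt{\mu_0(\sigma')\mu_1(\sigma')},
\]
where $\sigma'$ ranges over the outcomes of the round. These terms telescope to at most $1$. Since $\mu_1(\sigma)\le T\sqrt{\mu_0(\sigma)\mu_1(\sigma)}$ at the start of a round, the expected cost under $\mu_1$ is at most $2\lambda$.

Now also reject whenever the next query would take the cost above $60\lambda$. Under $\mu_1$, each of the two reasons to reject has probability at most $1/30$. Under $\mu_0$, acceptance has probability at most $30/T$. Thus
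\[
\Pr_{\mu_1}(\text{reject})+\tfrac T{900}\Pr_{\mu_0}(\text{accept})\le\tfrac1{10}.
\]
Consider the finite game in which one player picks a deterministic test of cost at most $60\lambda$, the other picks $x\in f^{-1}(1)$ and $y\in f^{-1}(0)$, and the loss is $\mathbf 1[\text{reject }x]+\frac T{900}\mathbf 1[\text{accept }y]$. The expected loss depends only on the marginals of $x$ and $y$, so the value of the game is at most $1/10$. The minimax theorem gives the required test.
\end{proof}

Taking $T=900$ and $\lambda=901z(f)$, we obtain a test for $f$ of cost $O(z(f))$ that errs with probability at most $1/10$ on every input. We call it the \emph{basic test} of $f$.

\subsection{Two Formulas Joined by a Gate}

Let $g$ and $s$ have disjoint variables, with priors $\alpha$ and $\beta$. For $i,k\in\{0,1\}$, \emph{world $ik$} is the distribution $\alpha_i\times\beta_k$. Fix a strategy on all the variables, abbreviate $\alpha_i(\sigma)$ to $\alpha_i$ and $\beta_k(\sigma)$ to $\beta_k$, and put
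\[
D_g^k=\tfrac12\sum_\sigma\beta_k\big(\sqrt{\alpha_1}-\sqrt{\alpha_0}\big)^2,
\qquad
D_s^i=\tfrac12\sum_\sigma\alpha_i\big(\sqrt{\beta_1}-\sqrt{\beta_0}\big)^2 .
\]
So $D_g^k$ is the squared Hellinger distance between worlds $0k$ and $1k$, and $D_s^i$ is that between worlds $i0$ and $i1$. By Claims~\ref{cl:side} and~\ref{cl:zero}, the expected amount spent on $g$ is at least $z(\alpha)D_g^k$ in world $1k$, and at least $z(\alpha)D_g^k/20$ in world $0k$. The same holds for $s$. We use these bounds throughout this subsection.

\begin{claim}\label{cl:and}
$z(g\wedge s)\ge z(g)+z(s)$.
\end{claim}
\begin{proof}
Take $\alpha,\beta$ optimal, and let $p=z(g)/(z(g)+z(s))$. Let $\mu_1$ be world $11$. Let $\mu_0$ be world $01$ with probability $p$, and world $10$ otherwise. By convexity, $D\le pD_g^1+(1-p)D_s^1$. Hence $C_1\ge z(g)D_g^1+z(s)D_s^1\ge(z(g)+z(s))D$.
\end{proof}

\begin{claim}\label{cl:or}
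$z(g\vee s)\ge\frac{141}{140}\min\{z(g),z(s)\}$.
\end{claim}
\begin{proof}
Take $\alpha,\beta$ optimal, and let $\ell$ be the minimum in the statement. Let $\mu_0$ be world $00$, and let $\mu_1$ be the even mixture of worlds $10$ and $01$. Then
\[
D\le\tfrac12(D_g^0+D_s^0),\qquad C_1\ge\tfrac\ell2\Big(D_g^0+D_s^0+\tfrac1{20}(D_g^1+D_s^1)\Big).
\]
Let $E=1-\sum_\sigma\sqrt{\alpha_0\alpha_1\beta_0\beta_1}$ be the squared Hellinger distance between worlds $01$ and $10$. By the AM--GM inequality,
\[
D_g^0+D_g^1=2-\sum_\sigma(\beta_0+\beta_1)\sqrt{\alpha_0\alpha_1}\le2E,
\]
and likewise $D_s^0+D_s^1\le2E$. The triangle inequality through world $11$ gives $E\le2(D_g^1+D_s^1)$. Together these yield $D_g^0+D_s^0\le7(D_g^1+D_s^1)$, so $C_1\ge\frac{141}{140}\ell D$.
\end{proof}

To prove Theorem~\ref{thm:flat} we use the same prior, but give world $01$ only a small weight $q$. Informally, once $g$ is found to be false, the odds are $q$ to $1$ against $s$ being true. A test for $s$ is then useful only if its false positive rate is $O(q)$. If no such test is cheap, the reservation value must rise. The next inequality makes this precise for arbitrarily interleaved strategies. Its proof is in Appendix~\ref{app:ineq}.

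\begin{claim}\label{cl:ineq}
Let $a,b\ge0$ and $0<q\le1/2$. Put $T=1/(800q)$ and $m=\sqrt{(1-q)a^2+qb^2}$. Then
\begin{multline*}
\Big(1+\frac q{80}\Big)(m-1)^2\le(1-q)(a-1)^2\\
+q\Big[\tfrac1{20}b^2(a-1)^2+2\cdot10^5\,a^2(b-1)^2+10(b^2-T)_++3(a^2-1)(b^2-1)\Big].
\end{multline*}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Take $K=2\cdot10^7$. The tests of a given maximum cost form a compact set, so the case $\gamma=0$ follows from the case $\gamma>0$ by taking a limit. Let $\gamma>0$, and put
\[
\ell=z(g),\qquad q=160\gamma,\qquad T=1/(800q),\qquad\lambda=10^4\ell .
\]
Note that $90/T\le K\gamma$. If $T\le90$, the test that always accepts will do. So assume $T>90$, which implies $q<1/2$. By Claim~\ref{cl:test}, it suffices to show that every prior for $s$ admits a strategy satisfying~\eqref{eq:profit}.

Suppose that some prior $\beta$ does not. Then $z(\beta)\ge\lambda/T$, and $C_1\ge\lambda H_T$ for every strategy for $s$. Let $\alpha$ be optimal for $g$. Let $\mu_0$ be world $00$. Let $\mu_1$ be world $01$ with probability $q$, and world $10$ otherwise. Bounding the amounts spent on $g$ and on $s$ in both of these worlds, every strategy satisfies
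\[
C_1\ge(1-q)\Big[\ell D_g^0+\frac\lambda{20T}D_s^1\Big]+q\Big[\frac\ell{20}D_g^1+\lambda\sum_\sigma\alpha_0(\beta_1-T\beta_0)_+\Big].
\]
Since $(1-q)\lambda/(20T)\ge2\cdot10^5q\ell$ and $\lambda\ge5\ell$, we obtain
\begin{equation}\label{eq:cost}
C_1/\ell\ge(1-q)D_g^0+q\Big[\tfrac1{20}D_g^1+2\cdot10^5D_s^1+5\sum_\sigma\alpha_0(\beta_1-T\beta_0)_+\Big].
\end{equation}

For each transcript, apply Claim~\ref{cl:ineq} with $a^2=\alpha_1/\alpha_0$ and $b^2=\beta_1/\beta_0$, and multiply by $\alpha_0\beta_0/2$. Both sides become continuous functions of $(\alpha_0,\alpha_1,\beta_0,\beta_1)$, so the resulting inequality also holds when $\alpha_0\beta_0=0$. Now sum over the transcripts. The left side gives $(1+q/80)D$. The last term on the right contributes a multiple of
\[
\sum_\sigma(\alpha_1-\alpha_0)(\beta_1-\beta_0)=0,
\]
because $\sum_\sigma\alpha_i\beta_k=1$ in each world. The other terms give the right side of~\eqref{eq:cost}. Therefore $C_1\ge(1+2\gamma)\ell D$ for every strategy. So $z(g\vee s)\ge(1+2\gamma)z(g)$, a contradiction.
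\end{proof}

\section{Evaluation without Errors}

In this section we construct a zero-error algorithm of expected cost $O(z(f))$. Section~\ref{sec:skeleton} reduces the formula to a search problem on a tree. Section~\ref{sec:locate} carries out the search with tests, and Section~\ref{sec:verify} verifies the result. We fix $\delta=10^{-9}$. All constants hidden by $O(\cdot)$ are absolute.

\subsection{A Tree of Macro-Boxes}\label{sec:skeleton}

For an OR gate $w$, call its children $g_w$ and $s_w$, with $z(g_w)\ge z(s_w)$. The \emph{skeleton} of $f$ is the subtree obtained by starting at the root, following both children of each AND gate, and following only $g_w$ at each OR gate $w$. The subformula $s_w$ is the \emph{macro-box} of $w$. From now on, nodes, leaves, paths and ancestors refer to the skeleton. By induction on $u$:
\begin{equation}\label{eq:path}
\text{$u$ is false}\iff\text{some path from $u$ to a false leaf has only false macro-boxes.}
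\end{equation}

We spread $z(f)$ over the skeleton as a \emph{budget} $B$. The root has budget $z(f)$. An OR gate $w$ passes its whole budget to $g_w$. An AND gate divides its budget between its children in proportion to their reservation values. Finally, let $\Delta_w=z(w)-z(g_w)\ge0$ for each OR gate $w$.

\begin{claim}\label{cl:budget}
The following statements hold.
\begin{enumerate}
\item $B(u)\ge z(u)$ for every node $u$. The budgets of any antichain of nodes sum to at most $z(f)$.
\item $z(s_w)\le\frac{140}{141}B(w)$ for every OR gate $w$.
\item The macro-boxes on any downward path from $u$ satisfy $\sum z(s_w)\le400B(u)$.
\item $\sum_w\Delta_w\le z(f)$. On any downward path, $\sum_w\Delta_w/B(w)\le1$.
\end{enumerate}
\end{claim}
\begin{proof}
The ratio $z/B$ is $1$ at the root. By Claim~\ref{cl:and}, it does not increase from an AND gate to a child. From an OR gate $w$ to $g_w$ it drops by $\Delta_w/B(w)$. This gives $B\ge z$ and the path bound in (4). The antichain bound holds because each budget is the sum of the budgets of the children. The bound $\sum_w\Delta_w\le z(f)$ follows by induction from Claim~\ref{cl:and}, and (2) follows from Claim~\ref{cl:or}.

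For (3), the disjunction of the macro-boxes on the path is a restriction of $u$. By Claims~\ref{cl:zero} and~\ref{cl:and},
\[
\sum z(s_w)\le20\sum z(\neg s_w)\le20\,z\Big(\bigwedge\neg s_w\Big)\le400\,z\Big(\bigvee s_w\Big)\le400z(u).\qedhere
\]
\end{proof}

We search the skeleton by a \emph{scan}. Order the children of each AND gate by an independent fair coin, and go through the leaves in the resulting depth-first order. A leaf below a \emph{marked} node is skipped, and any other leaf is read. If the leaf is false, we perform a \emph{climb}, which either marks one OR ancestor of that leaf or \emph{halts} the scan. The rule for climbing will be specified later.

\begin{claim}\label{cl:scan}
Suppose that the outcome of a climb is a fixed function of its starting leaf. In a scan of the subtree of $u$, the leaves read and the nodes marked in this subtree have expected total budget at most $2B(u)$. This remains true if some nodes are marked in advance and not counted.
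\end{claim}
\begin{proof}
Let $W_u$ be this expectation. Let $p_u$ be the probability that the scan of the subtree is interrupted, by a climb that halts or marks a proper ancestor of $u$. We show by induction that $W_u\le2(1-p_u/2)B(u)$. This is clear for a leaf and for a node marked in advance.

If $u$ is an OR gate with child $g$, then $u$ is marked with probability $p_g-p_u$. So
\[
W_u=W_g+(p_g-p_u)B(u)\le(2-p_u)B(u).
\]
If $u$ is an AND gate with children $g,h$, then $p_u=p_g+p_h-p_gp_h$. A child is skipped exactly when the other comes first and is interrupted. So
\[
W_u=(1-p_h/2)W_g+(1-p_g/2)W_h\le2(1-p_g/2)(1-p_h/2)B(u)\le2(1-p_u/2)B(u).\qedhere
\]
\end{proof}

Suppose that $f(x)=1$. Walk down from the root to both children of each AND gate, and from an OR gate $w$ to $g_w$ whenever $g_w$ is true. The walk visits only true nodes. It ends at true leaves, and at OR gates with $g_w$ false and $s_w$ true. We call these gates the \emph{exits} of $x$. They form an antichain, and every false leaf lies below an exit.

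\subsection{Locating a Certificate}\label{sec:locate}

We equip each macro-box with a sequence of tests, which are cheap when the macro-box is false and rarely accept it.

\begin{claim}\label{cl:probe}
For each OR gate $w$ and integer $r\ge0$, there is a randomized procedure $P_{w,r}$, called a \emph{probe}, with the following properties.
\begin{enumerate}
\item If $s_w$ is true, it accepts with probability at least $1-\delta$ and has expected cost $O((r+1)B(w))$.
\item If $s_w$ is false, it accepts with probability at most $\frac\delta2\,4^{-r}\Delta_w/B(w)$ and has expected cost $O(z(s_w))$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $h$ be the least positive integer with
\[
10K\cdot9^{-h}\le\tfrac\delta2\,4^{-r}z(s_w)/B(w).
\]
Run a walk from $0$ that repeats the basic test of $s_w$, moving up by one on acceptance and down by one on rejection. If the walk reaches $-10$, reject. If it first reaches $h$, run the test of Theorem~\ref{thm:flat} ten times, with $\gamma=\Delta_w/z(g_w)$, and accept if any run accepts.

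Suppose that $s_w$ is true. By the gambler's ruin bounds, the walk reaches $-10$ with probability at most $9^{-10}$, and takes $O(h)$ steps in expectation. So the probe rejects with probability at most $9^{-10}+10^{-10}\le\delta$. Its expected cost is $O(h\,z(s_w)+z(g_w))$. This is $O((r+1)B(w))$, because $h=O\big(1+r+\log(B(w)/z(s_w))\big)$.

Suppose that $s_w$ is false. The walk takes $O(1)$ steps in expectation, and reaches $h$ with probability at most $9^{-h}$. So the expected cost is $O(z(s_w)+9^{-h}z(g_w))=O(z(s_w))$. The probe accepts with probability at most $9^{-h}\cdot10K\Delta_w/z(g_w)$. The stated bound follows from $z(s_w)\le z(g_w)$.
\end{proof}

Let $j(u)=\lceil\log_2B(u)\rceil$ be the \emph{level} of $u$, and let $J$ be the level of the root. Levels do not decrease as we move up. Each probe has its own coins and is run at most once. If it is consulted again, its stored answer is used. The \emph{tentative scan} is the scan whose climbs follow Algorithm~\ref{alg:climb}. A climb from a leaf with no OR ancestor simply halts.

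\begin{algorithm}[ht]
\caption{Tentative climb from a false leaf $y$}\label{alg:climb}
\For{each round $t$, from the lowest level of an OR ancestor of $y$ up to $J$}{
  \For{each OR ancestor $w$ of $y$ with $j(w)\le t$, from bottom to top}{
    \lIf{$P_{w,\,t-j(w)}$ accepts}{mark $w$ and end the climb}
  }
}
halt the scan\;
\end{algorithm}

The climb moves along a line of macro-boxes, doubling its reach in each round. It also returns to the macro-boxes that it has passed, which lets it recover from false negatives.

\begin{claim}\label{cl:tentative}
On every input, the tentative scan has expected cost $O(z(f))$. Each OR gate $w$ with a false macro-box is marked with probability at most $\delta\Delta_w/B(w)$. If $f(x)=1$, the scan halts with probability at most $2\delta$.
\end{claim}
\begin{proof}
The second statement follows by summing Claim~\ref{cl:probe}(2) over $r$.

For the third, a climb that halts starts below some exit $w$, and the probes $P_{w,0},\dots,P_{w,J-j(w)}$ must all reject. For a given exit, this has probability at most
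\[
\delta^{J-j(w)+1}\le\delta\,2^{j(w)-J}\le2\delta B(w)/z(f).
\]
Now sum over the antichain of exits.

It remains to bound the cost. Once the coins of all probes are fixed, the outcome of a climb depends only on its starting leaf. By Claim~\ref{cl:scan}, the leaves cost at most $2z(f)$ in expectation, and
\begin{equation}\label{eq:marked}
\sum_wB(w)\Pr(w\text{ is marked})\le2z(f).
\end{equation}

\smallskip\noindent\textbf{True macro-boxes.}
Let $s_w$ be true, and let $E_w$ be the event that some probe at $w$ is run. This event is independent of the coins of the probes at $w$. These probes are first run in the order $r=0,1,\dots$, and none is run after one has accepted. Hence $P_{w,r}$ is run with probability at most $\delta^r\Pr(E_w)$. Also, $w$ is marked with probability at least $(1-\delta)\Pr(E_w)$, so~\eqref{eq:marked} gives
\begin{equation}\label{eq:reached}
\sum_{w:\,s_w=1}B(w)\Pr(E_w)=O(z(f)).
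\end{equation}
The decision to run a probe does not depend on its own coins. So the probes at $w$ cost $O\big(\sum_r(r+1)\delta^r\big)B(w)\Pr(E_w)$ in expectation, and the total is $O(z(f))$.

\smallskip\noindent\textbf{False macro-boxes.}
For the same reason, the expected cost of these probes is at most a constant times the expected sum of $z(s_w)$ over all consultations. By Claim~\ref{cl:budget}(3), round $t$ of a climb adds at most $400\cdot2^t$ to this sum. So a climb that ends in round $t$ adds $O(2^t)$. At most one climb halts, and it adds $O(z(f))$. A climb that marks $w$ through $P_{w,r}$ adds $O(2^rB(w))$, and each node is marked at most once. If $s_w$ is true, the expected contribution of $w$ is therefore
\[
O\Big(\sum_r(2\delta)^r\Big)B(w)\Pr(E_w).
\]
If $s_w$ is false, it is $O\big(\sum_r2^r4^{-r}\big)\Delta_w$. By~\eqref{eq:reached} and Claim~\ref{cl:budget}(4), these contributions sum to $O(z(f))$.
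\end{proof}

\subsection{Verifying the Certificate}\label{sec:verify}

\begin{thm}\label{thm:lv}
There is an absolute constant $A$ such that every read-once formula $f$ has a zero-error algorithm with expected cost at most $A\,z(f)$ on each $1$-input, and at most $A\,z(\neg f)$ on each $0$-input.
\end{thm}

\begin{proof}
We use induction on the number of variables, and choose $A\ge1$ at the end. The constants in $O(\cdot)$ do not depend on $A$. A literal is evaluated by reading it. Otherwise, every macro-box $s$ has a zero-error algorithm by induction. Its expected cost is at most $A\,z(s)$ if $s$ is true and, by Claim~\ref{cl:zero}, at most $20A\,z(s)$ in any case. Each call to such an algorithm uses fresh coins. Consider Algorithm~\ref{alg:certify}.

\begin{algorithm}[ht]
\caption{$\textsc{Certify}(f)$}\label{alg:certify}
\textbf{Phase 1.} Run the tentative scan\;
\textbf{Phase 2.} If it did not halt, evaluate $s_w$ recursively for every marked $w$ that has no marked proper ancestor. Call $w$ \emph{settled} if $s_w$ is true\;
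\textbf{Phase 3.} Run a new scan with a fresh random order, in which only the settled nodes are marked in advance. A climb now evaluates the macro-boxes above its leaf recursively, from bottom to top. It marks the first gate whose macro-box is true, and halts if there is none\;
Output $0$ if Phase 3 halts, and $1$ otherwise\;
\end{algorithm}

If Phase 3 halts, it has found a path from the root to a false leaf with only false macro-boxes. If it does not halt, every false leaf lies below a true macro-box. By~\eqref{eq:path}, the output is always correct.

\smallskip\noindent\textbf{Cost on any input.}
Phase 1 costs $O(z(f))$. The gates treated in Phase 2 form an antichain. By Claim~\ref{cl:budget}(1,2), their true macro-boxes cost at most $\frac{140}{141}Az(f)$. By Claims~\ref{cl:tentative} and~\ref{cl:budget}(4), their false macro-boxes cost at most
\[
\sum_w\frac{\delta\Delta_w}{B(w)}\cdot20A\,z(s_w)\le20\delta Az(f)
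\]
in expectation.

In Phase 3, by Claim~\ref{cl:budget}(3), a climb that marks $w$ has expected cost at most $8000A\,B(w)$. A climb that halts has expected cost at most $8000Az(f)$. The outcome of a climb depends only on its leaf, so Claim~\ref{cl:scan} bounds the expected cost of Phase 3 by $24000Az(f)$. In total, $\textsc{Certify}(f)$ has expected cost at most
\begin{equation}\label{eq:any}
\big(24001A+O(1)\big)z(f).
\end{equation}

\smallskip\noindent\textbf{Cost on a $1$-input.}
Here Phase 3 is much cheaper. The leaves that lie below no exit are true, and cost at most $z(f)$ together. A climb that starts below an exit $w$ ends at or below $w$. By Claim~\ref{cl:scan}, the subtree of $w$ has expected cost at most $16000A\,B(w)$, whatever happened in the first two phases. It costs nothing if $w$ or one of its ancestors is settled.

We claim that this last event has probability at least $1-3\delta$. Since $g_w$ is false, we can use~\eqref{eq:path} to fix a path from $g_w$ to a false leaf $y$ with only false macro-boxes. Suppose that the tentative scan does not halt, and marks no ancestor of $y$ that has a false macro-box. By Claims~\ref{cl:tentative} and~\ref{cl:budget}(4), this has probability at least $1-2\delta-\delta$. Since $y$ is false and the scan did not halt, some ancestor of $y$ is marked. The highest such ancestor has a true macro-box, so it is settled. By the choice of the path, it is $w$ or an ancestor of $w$. This proves the claim.

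Summing over the exits, Phase 3 has expected cost at most $(1+48000\delta A)z(f)$. So on a $1$-input, $\textsc{Certify}(f)$ has expected cost at most
\begin{equation}\label{eq:one}
\Big(\big(\tfrac{140}{141}+48020\delta\big)A+O(1)\Big)z(f).
\end{equation}

\smallskip\noindent\textbf{The algorithm.}
First guess $f(x)$ with error at most $\delta$, by a majority of $O(1)$ basic tests. If the guess is $1$, run $\textsc{Certify}(f)$. Otherwise, run $\textsc{Certify}(\neg f)$ and negate its output. The answer is always correct.

On a $1$-input, we combine~\eqref{eq:one} with the bound~\eqref{eq:any} for $\neg f$, and use $z(\neg f)\le20z(f)$. The expected cost is at most
\[
\Big(\big(\tfrac{140}{141}+48020\delta+480020\delta\big)A+O(1)\Big)z(f)\le\Big(\tfrac{281}{282}A+O(1)\Big)z(f).
\]
This is at most $A\,z(f)$ when $A$ is a large enough absolute constant. For a $0$-input, exchange the roles of $f$ and $\neg f$.
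\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:lv} and Claim~\ref{cl:zero}, $R_0(f)\le20A\,z(f)$. By Claim~\ref{cl:lower}, an algorithm with error $\varepsilon$ has expected cost at least $(1-2\varepsilon)^2z(f)/2$ on some input. Both statements follow with $C=360A$.
\end{proof}

\section{Conclusion and Further Directions}

We have shown that the Las Vegas complexity, the Monte Carlo complexity and the reservation value of a read-once formula all agree up to absolute constants.

Three questions remain. First, on well-balanced formulas Santha obtains the exact factor $1-2\varepsilon$ between the two complexities. We prove neither this exact relation for general formulas nor a linear dependence on $1-2\varepsilon$. Second, our algorithm uses the reservation values of the subformulas and tests that come from the minimax theorem, and we do not know how to compute these efficiently. Third, it is natural to ask whether Theorem~\ref{thm:main} extends to read-once formulas with threshold gates.

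\appendix

\section{Proof of Claim~\ref{cl:ineq}}\label{app:ineq}

Let $\bar m=(1-q)a+qb$ and $d=m-\bar m$. Expanding the squares gives
\[
m^2-\bar m^2=q(1-q)(a-b)^2,\qquad(m-1)^2=(1-q)(a-1)^2+q(b-1)^2-2d .
\]
In particular, $d\ge0$ and $(m-1)^2\le(a-1)^2+(b-1)^2$. Put $X=b|a-1|$ and $Y=a|b-1|$. After subtracting $(1-q)(a-1)^2$ and dividing by $q$, it suffices to prove
\begin{equation}\label{eq:goal}
\tfrac{81}{80}(b-1)^2+\tfrac1{80}(a-1)^2-3(a^2-1)(b^2-1)\le\frac{2d}q+\frac{X^2}{20}+2\cdot10^5\,Y^2+10(b^2-T)_+ .
\end{equation}

\medskip\noindent\textbf{Case I: $a\ge1/20$.}
Here $|b-1|\le20Y$, $|a-1|\le20a$ and $a+1\le21a$. Since $1\le b+|b-1|$, we have $|a-1|\le X+20Y$. Hence
\[
|(a^2-1)(b^2-1)|=(a+1)|b-1|\cdot(b+1)|a-1|\le21Y(2X+20Y).
\]
The left side of~\eqref{eq:goal} is therefore at most
\[
405Y^2+\Big(\frac{X^2}{40}+10Y^2\Big)+126XY+1260Y^2 .
\]
Since $126XY\le X^2/40+158760Y^2$, this is at most $X^2/20+160435Y^2$, as required.

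\medskip\noindent\textbf{Case II: $a<1/20$.}
Here $(b-1)^2\le1+b^2$, $(a-1)^2\le1$ and $(a^2-1)(b^2-1)\ge\frac{399}{400}-b^2$. So the left side of~\eqref{eq:goal} is at most $5b^2-1.9$. If $b\le1/2$, this is negative. If $b^2\ge2T$, then $10(b^2-T)_+\ge5b^2$.

It remains to consider $b>1/2$ with $b^2<2T$. Then $qb^2<1/400$, so $m^2<1/200$ and $m<1/14$. Also $b-a\ge0.9b$. Using $\bar m\le m$ and $q\le1/2$,
\[
\frac{2d}q=\frac{2(1-q)(a-b)^2}{m+\bar m}\ge\frac{(1-q)(a-b)^2}{m}\ge\tfrac12\cdot0.81\cdot14\,b^2\ge5b^2 .
\]
This proves~\eqref{eq:goal} in all cases. \qed

\end{document}
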